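\documentclass[preprint,3p]{elsarticle}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\quot}{\mathbb{R}^3\rtimes S^2}
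\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Uniform Estimates of the Convection-Diffusion Kernels on SE(3)\\ and on All Lie Groups of Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider left-invariant convection-diffusion equations on SE(3) and, more generally, on any connected Lie group of polynomial growth. The drift is arbitrary, and it may be needed for hypo-ellipticity, as in Mumford's direction process. We prove that at every time the kernel has a Gaussian upper bound around its maximum and a matching lower bound near that maximum. We also prove that doubling the time changes its height by a bounded factor, and that its Fisher information is at most $C/t$. All constants depend only on the dimension. They do not depend on the diffusion matrix, the drift, the time or the group. A consequence is a reverse Poincar\'e inequality with the optimal rate, which is new already for the planar direction process. On the space $\quot$ of positions and orientations we make the estimates explicit in all model parameters, and we determine exactly how many resolvent kernels must be convolved to remove their singularity.
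\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}
Convection-diffusion equations on the Euclidean motion groups are used to complete and enhance contours in images \cite{Mu,DA,DF}. The kernel of Mumford's direction process on SE(2) was expressed in Mathieu functions in \cite{DA}, and Portegies and Duits \cite{PD} expressed the three-dimensional kernels in spheroidal wave functions. These formulas are Fourier integrals of eigenfunction series, from which the height and the shape of a kernel are hard to read off. Applications therefore rely on approximations of Gaussian type. Those in \cite[Section 5]{PD} cover pure diffusion only, and their justification \cite{ER} is local, with constants that depend on the coefficients. This raises the question that we answer here: can the kernel be estimated for all times, all diffusion matrices and all drifts, with constants that depend on none of them?

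For a fixed generator much is known. On groups of polynomial growth, sub-Laplacians without drift satisfy two-sided Gaussian bounds \cite{VSC}. Alexopoulos \cite{Al} extended these to a centered drift, assuming that the diffusion directions alone generate the Lie algebra; see also \cite{Du}. A non-centered drift can then be centered by conjugation with a character, but the resulting bounds contain exponential factors and do not give the height of the moving peak. On nilpotent groups, the large time behavior with a non-centered drift is described by the limit theorems of B\'enard and Breuillard \cite{BB}. When the drift is needed for hypo-ellipticity, even the planar direction process is a subject of current work. Its small time expansion is studied in \cite{Pe}. For large times, Arnaudon, B\'en\'efice, Bonnefont and F\'eral \cite{ABBF} bound the angular derivative of its semigroup with the rate $t^{-1/4}$ in a reverse Poincar\'e inequality, and, on the universal cover, with the rate $t^{-1/2}\log t$ in the supremum norm. In all of these results the constants depend on the generator.

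Uniformity in the generator has been studied without drift, where it reduces to uniform volume doubling of left-invariant metrics. Eldredge, Gordina and Saloff-Coste conjectured this property for compact groups, and proved it for SU(2), for the quotients of $\mathrm{SU}(2)\times\R^n$ and for nilpotent groups \cite{EGS1,EGS2,EGS3}; see also \cite{BZ,So}.

A drift causes a difficulty of another kind, because no suitable distance is given in advance. The control cost does not describe the bulk of the kernel. A walker in the direction process can travel a distance $t$ at no cost, while for large $t$ it typically travels a distance of order $\sqrt t$. In general the effective drift and diffusivity change with time, at scales that depend on the coefficients.

\subsection{Left-Invariant Convection-Diffusion Operators}
Let $G$ be a connected Lie group of dimension at most $d$, with Lie algebra $\fg$. We assume that $G$ has polynomial growth. By \cite{Gu,Je} this means that all eigenvalues of all operators $\Ad(g)$ have modulus one. Examples are the groups SE($n$), their covers, and all compact and all nilpotent groups. Such a group is unimodular, and we write $|A|$ for the Haar measure of a set $A$.

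Let $\{\mA_i\}$ be a basis of left-invariant vector fields. For a positive semi-definite matrix $\mathbf{D}$ and a vector $\mathbf{a}$ we consider
\begin{equation}\label{eq:Q}
\boxed{Q=-\sum_i a_i\mA_i+\sum_{i,j}\mA_iD_{ij}\mA_j=-X_0+\sum_{i\ge1}X_i^2 ,}
\end{equation}
where the second form is obtained by diagonalizing $\mathbf D$. Our only assumption on $Q$ is the parabolic H\"ormander condition:
\begin{equation}\label{eq:H}
\text{$X_1,X_2,\dots$ and the iterated brackets of $X_0,X_1,X_2,\dots$ of length $\geq 2$ span $\fg$.}
\end{equation}
Then $e^{tQ}U=U*K_t$, where $(U*K_t)(g)=\int U(h)K_t(h^{-1}g)\,\rmd h$ and the kernel $K_t$ is a smooth probability density.

\subsection{The Space of Positions and Orientations}
Let $H\subset\mathrm{SE}(3)$ be the group of rotations about $\be_z$, and let $\quot=\mathrm{SE}(3)/H$, with elements $(\by,\bn)$ and measure $\rmd\by\,\rmd\sigma(\bn)$. On this space we consider
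\begin{equation}\label{eq:legal}
\boxed{Q=D_{11}\|\bn\times\nabla\|^2+D_{33}(\bn\cdot\nabla)^2+D_{44}\Delta_{S^2}-a\,\bn\cdot\nabla ,}
\end{equation}
with $D_{44}>0$, $D_{11},D_{33}\ge0$, $a\in\R$ and $(D_{11},D_{33},a)\neq(0,0,0)$. This family contains the hypo-elliptic diffusion $Q_1$ ($D_{11}=a=0$), the direction process $Q_2$ ($D_{11}=D_{33}=0$, $a=1$) and the elliptic diffusion of \cite{PD}.

\subsection{Relation with Stochastic Processes}\label{se:stoch}
The kernel of \eqref{eq:Q} is the density of the diffusion $(g_t)$ on $G$ that starts at the identity $e$ and has generator $X_0+\sum_{i\geq1} X_i^2$. Its paths are continuous, and its increments $g_s^{-1}g_t$ are independent and stationary. We denote the law of $g_t$ by $\mu_t$.

The function $g\mapsto K_t(g^{-1})$ is the kernel of \eqref{eq:Q} with $X_0$ replaced by $-X_0$. A statement about all generators is therefore equivalent to its \emph{mirror image}, in which left and right are exchanged.

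\subsection{Contributions of the Paper}
We call a subset $\Omega$ of a Lie group a \emph{domain} if it is open, connected, relatively compact, symmetric ($\Omega^{-1}=\Omega$) and contains $e$. We write $\Omega^m$ for its $m$-fold product and $|x|_\Omega=\min\{m\ge0 : x\in\Omega^m\}$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$.

Our main result is Theorem \ref{th:main}. Let $p_t$ be a point where $K_t$ is maximal. We construct a domain $\Omega_t$, whose powers have polynomial growth, such that
\[
\frac{c}{|\Omega_t|}\,\mathbf 1_{\Omega_t}(x)\le K_t(p_tx)\le\frac{C}{|\Omega_t|}\,e^{-c|x|_{\Omega_t}^2},
\qquad |\Omega_{2t}|\le C|\Omega_t|,\qquad
\int_G\sum_{i\ge1}\frac{|X_iK_t|^2}{K_t}\le\frac Ct .
\]
To our knowledge, these estimates were not known in this generality even with constants that depend on $Q$. For the family \eqref{eq:legal} we identify $\Omega_t$, up to bounded powers, with an explicit box. This leads to the closed-form estimate in Theorem \ref{th:explicit}, whose constants are absolute.

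The proof lets the kernel define its own geometry. We measure an element of space-time $G\times\R$ by how much it displaces the kernel in $\mathbb L_2$. A martingale argument shows that the diffusion moves slowly in this sense. Since its paths are continuous, it stays in bounded powers of a \emph{connected} set, and connected sets grow polynomially with a degree bounded in terms of $d$. This limits the decay of the kernel at all later times, and an induction over time scales closes the argument.

Several ingredients have precedents. That slow decay of an $\mathbb L_2$-norm, or slow growth of entropy, forces approximate invariance is known from \cite{KV,BDKY,Ta}. Doubling is propagated from one scale to larger ones in \cite{BT}. The sources of the geometric arguments are given in \ref{app:growth}.

\subsection{Outline of the Paper}
Section \ref{se:doubling} establishes the doubling property of the kernels. Section \ref{se:gauss} derives the Gaussian and gradient estimates from it and ends with the main theorem. Section \ref{se:explicit} treats $\quot$ and the time-integrated kernels, and Section \ref{se:conclusion} concludes. The growth of connected sets is proved in \ref{app:growth}.

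\section{Derivation of the Doubling Property of the Kernels}\label{se:doubling}

\subsection{Growth of Connected Sets}
We need two geometric facts. Neither involves the generator.

\begin{proposition}\label{pr:growth}
There are $m_0,\nu,C$, depending only on $d$, such that every domain $A$ in a connected Lie group of polynomial growth and dimension at most $d+1$ satisfies
\[
|A^m|\le C\,m^{\nu}\,|A^{m_0}|\qquad\text{for all } m\ge1 .
\]
\end{proposition}

The proof is given in \ref{app:growth}. For metric balls this is the uniform volume doubling discussed in the introduction. Here it is only a tool, and we need it for sets that are not known to be balls.

\begin{lemma}\label{le:chain}
Let $\Omega\subset G$ be a domain, and let $W\ni e$ be connected with $|W\Omega|\le L|\Omega|$. Then $|w|_\Omega\le 3L$ for all $w\in W$.
\end{lemma}
\begin{proof}
The set $\Omega^j$ is open and contains the closure of $\Omega^{j-1}$. Since $W$ is connected, the values of $|\cdot|_\Omega$ on $W$ therefore form an interval of integers. If $|w_j|_\Omega=3j$, the sets $w_j\Omega$ are disjoint subsets of $W\Omega$, so there are at most $L$ of them.
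\end{proof}

\subsection{A Preliminary Bound for Small Times}
The induction over time scales starts from a crude bound, with constants that depend on the generator.

\begin{lemma}\label{le:crude}
There are $C_Q$ and $\nu_Q$ such that $\|K_t\|_\infty\le C_Q\,t^{-\nu_Q}$ for all sufficiently small $t$.
\end{lemma}
\begin{proof}
We use the following result of Kusuoka and Stroock \cite[Section 3]{KS}. Suppose that smooth vector fields on Euclidean space are bounded with all their derivatives, and satisfy the parabolic H\"ormander condition at the starting point. Then the density of their diffusion is $O(t^{-\nu_Q})$ for $t\le1$ and some $\nu_Q$, uniformly in space.

Apply this in a chart at $e$, after cutting off the vector fields. Write $\mu_t=\alpha_t+\beta_t$, where $\alpha_t$ is the contribution of the paths that stay in a small fixed neighborhood of $e$. Then $\alpha_t$ has a density of size $O(t^{-\nu_Q})$, and $\beta_t$ has mass at most $2^{-\nu_Q-1}$ for small $t$. Iterating $\mu_t=\alpha_{t/2}*\mu_{t/2}+\beta_{t/2}*\mu_{t/2}$ gives
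\[
\mu_t=\sum_{j\ge1}\beta_{t/2}*\dots*\beta_{t/2^{j-1}}*\alpha_{t/2^j}*\mu_{t/2^j}.
\]
The $j$-th term has a density of size $O(2^{-j}t^{-\nu_Q})$.
\end{proof}

It follows that $K_t\in\mathbb L_1\cap\mathbb L_\infty$ for all $t>0$. Hence $K_t=K_{t/2}*K_{t/2}$ vanishes at infinity and attains its maximum. We put
\[
\mE(t)=\|K_t\|_2^2,\qquad M(t)=\mE(t)/\mE(2t).
\]
The functions $\mE(t)$ and $\|K_t\|_\infty$ are non-increasing, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:L2Linf}
\mE(t)\le\|K_t\|_\infty\le\mE(t/2).
\end{equation}

\subsection{A Length Function on Space-Time}
The group $\GG=G\times\R$ also has polynomial growth. It carries the process $z_s=(g_s,s)$, and we identify $G$ with $G\times\{0\}$. We denote the left-regular representation of either group by $(\mL_zF)(w)=F(z^{-1}w)$.

Fix $t>0$. Let $\phi(T)=\max(0,\,1-|2T/t-3|)$ be the tent function on $[t,2t]$, and define
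\begin{equation}\label{eq:ell}
F(g,T)=\phi(T)K_T(g),\qquad
\boxed{\ell_t(z)=\frac{\|\mL_zF-F\|_2}{\|F\|_2},\quad z\in\GG .}
\end{equation}
The function $\ell_t$ is continuous and satisfies $\ell_t(z^{-1})=\ell_t(z)$ and $\ell_t(zw)\le\ell_t(z)+\ell_t(w)$. We have $\int\phi=t/2$ and $\int\phi^2=t/3$, so $\|F\|_2^2\ge t\,\mE(2t)/3$.

The function $z\mapsto\langle\mL_zF,F\rangle$ is non-negative and vanishes at infinity. Its integral over $\GG$ is $t^2/4$, and its integral over $G$ is $t/3$. It is at least $\|F\|_2^2/2$ exactly where $\ell_t\le1$. The set $\{\ell_t\le1\}$ is therefore compact, and
\begin{equation}\label{eq:volup}
|\{z\in\GG:\ell_t(z)\le1\}|\le\frac{3t}{2\mE(2t)},\qquad
|\{x\in G:\ell_t(x)\le1\}|\le\frac{2}{\mE(2t)} .
\end{equation}

The next lemma is the reason why the drift does no harm. The function $F$ almost solves the equation, so it is almost a martingale along the process.

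\begin{lemma}\label{le:exit}
For $0<\eta\le1$ and $s>0$,
\[
\PP\Big(\sup_{r\le s}\ell_t(z_r)\ge\eta\Big)\le2\exp\Big(-\frac{\eta^4\,t}{256\sqrt{M(t)}\,s}\Big).
\]
\end{lemma}
\begin{proof}
Let $F_1(g,T)=\phi'(T)K_T(g)$, and divide both $F$ and $F_1$ by $\|F\|_2$. Then $b:=\|F_1\|_2\le4\sqrt{M(t)}/t$. For a bounded function $\chi$ supported in $[t,2t]$, the semigroup property gives
\[
\E\big[\mL_{z_s}(\chi K)\big](g,T)=\chi(T-s)K_T(g).
\]
Taking $\chi=\phi$ and $\chi=\phi'$, we find $\E\,\mL_{z_s}F=F-\int_0^s\E\,\mL_{z_r}F_1\,\rmd r$. Since the increments of $z$ are independent and stationary,
\[
N_s=\mL_{z_s}F+\int_0^s\mL_{z_r}F_1\,\rmd r
\]
is a continuous martingale in $\mathbb L_2(\GG)$. Moreover,
\[
\E\|\mL_{z_\delta}F-F\|_2^2=2\langle F-\E\,\mL_{z_\delta}F,F\rangle\le2b\delta .
\]
Given the past up to time $s$, the second moment of $N_{s+\delta}-N_s$ is thus at most $(\sqrt{2b\delta}+b\delta)^2$. Summing over fine partitions improves this bound to $2b\delta$. Hence the real continuous martingale $m_s=\langle N_s-F,F\rangle$ has quadratic variation at most $2bs$.

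Now $\ell_t(z_s)^2=2-2\langle\mL_{z_s}F,F\rangle\le-2m_s+2bs$. If $bs\le\eta^2/4$, the event in question implies $\inf_{r\le s}m_r\le-\eta^2/4$. By the exponential martingale inequality, this has probability at most $\exp(-\eta^4/(64bs))$. If $bs>\eta^2/4$, the asserted bound exceeds one.
\end{proof}

For a given length function $\ell_t$ and threshold $\eta\leq 1$, we will use the stopping times
\begin{equation}\label{eq:stop}
\tau_0=0,\qquad\tau_{j+1}=\inf\{s\ge\tau_j:\ell_t(z_{\tau_j}^{-1}z_s)\ge\eta\}.
\end{equation}
By the strong Markov property, the gaps $\tau_{j+1}-\tau_j$ are independent and identically distributed. Lemma \ref{le:exit} bounds the probability that a gap is small.

\subsection{Propagation over Time Scales}
In the next lemma, $M(t)$ enters the prefactor but not the exponent of the growth in $j$.

\begin{lemma}\label{le:key}
For all $t>0$ and $j\ge1$ we have $\mE(2t)\le C\,M(t)^{\nu/2}\,2^{j\nu}\,\mE(2^{j+1}t)$.
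\end{lemma}
\begin{proof}
Take $\eta=1/(2m_0)$ in \eqref{eq:stop}, and let $A$ be the identity component of $\{\ell_t<2\eta\}$ in $\GG$. This is a domain, and $\ell_t\le1$ on $A^{m_0}$. By Proposition \ref{pr:growth} and \eqref{eq:volup},
\[
|A^m|\le C\,m^\nu\,t/\mE(2t).
\]
Since the paths are continuous, $z_s\in A^m$ for all $s\le\tau_m$.

By Lemma \ref{le:exit}, each gap is at least $\delta=ct/\sqrt{M(t)}$ with probability at least $1/2$. Put $T=2^{j+1}t$ and $m=2\lceil2T/\delta\rceil\le C2^j\sqrt{M(t)}$. With probability at least $1/2$, half of the first $m$ gaps are at least $\delta$, and then $\tau_m\ge2T$. Therefore
\[
\frac T2\le\int_T^{2T}\!\!\int_G\mathbf 1_{A^m}(g,s)\,K_s(g)\,\rmd g\,\rmd s\le\big(|A^m|\,T\,\mE(T)\big)^{1/2}.
\]
Inserting the bound on $|A^m|$ gives the result.
\end{proof}

\begin{theorem}\label{th:doubling}
For all $t>0$ we have $\mE(t)\le C\,\mE(2t)$.
\end{theorem}
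\begin{proof}
Put $u_i=\log_2M(2^it)\ge0$ for $i\in\mathbb Z$. By Lemma \ref{le:key} there is $c_1=c_1(d)$ such that
\[
u_{i+1}+\dots+u_{i+j}\le c_1+\tfrac{\nu}{2}u_i+j\nu\qquad\text{for all } i\in\mathbb Z,\ j\ge1 .
\]
For $L>0$, let $J(L)=\lceil c_1+\nu L/2\rceil$. If $u_i\le L$, then the next $J(L)$ terms have sum at most $(\nu+1)J(L)$. In particular, one of them is at most $\nu+1$.

By Lemma \ref{le:crude}, there are arbitrarily negative $i$ with $u_i\le\nu_Q+1$. Taking $L=\nu_Q+1$, we obtain an index $i<0$ with $u_i\le\nu+1$. From there on we take $L=\nu+1$ repeatedly. Every later term is then at most $(\nu+1)J(\nu+1)$. This bounds $u_0$ by a number that depends only on $d$.
\end{proof}

From now on we use without comment that $\mE(s)$, $\mE(t)$ and $\|K_t\|_\infty$ are comparable whenever $s$ and $t$ are, by Theorem \ref{th:doubling} and \eqref{eq:L2Linf}.

\section{Derivation of the Gaussian and Gradient Estimates}\label{se:gauss}

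\subsection{The Shape of the Kernel}
For $0<\eta\le1$, let $\Omega(t,\eta)$ be the identity component of $\{x\in G:\ell_t(x)<\eta\}$. It is a domain in $G$.

Right convolution with $\mu_s$ is a contraction that commutes with $\mL_x$. Hence $\|\mL_xK_T-K_T\|_2$ is non-increasing in $T$, and
\begin{equation}\label{eq:sandwich}
\frac{\|\mL_xK_{2t}-K_{2t}\|_2}{\sqrt{\mE(t)}}\le\ell_t(x)\le\frac{\|\mL_xK_t-K_t\|_2}{\sqrt{\mE(2t)}},\qquad x\in G .
\end{equation}

\begin{lemma}\label{le:vollow}
We have $|\Omega(t,\eta)|\ge c(d,\eta)/\mE(t)$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:exit} and Theorem \ref{th:doubling}, there is $s=c(d,\eta)t$ such that $\sup_{r\le s}\ell_t(z_r)<\eta/2$ with probability at least $1/2$. Fix one path $\zeta_r=(\gamma_r,r)$ with this property. For every other such path, $z_r\zeta_r^{-1}$ is a path in $G$ that starts at $e$ and satisfies $\ell_t<\eta$. Thus $\mu_s(\Omega(t,\eta)\gamma_s)\ge1/2$, and the Cauchy--Schwarz inequality gives $|\Omega(t,\eta)|\,\mE(s)\ge1/4$.
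\end{proof}

\begin{lemma}\label{le:shape}
There is $\eta_1=\eta_1(d)>0$ such that $\Omega=\Omega(t/4,\eta_1)$ satisfies
\[
c\le|\Omega|\,\|K_t\|_\infty\le2,\qquad|\Omega^m|\le Cm^\nu|\Omega|,
\]
and such that, for every maximum point $p$ of $K_t$,
\[
\tfrac12\|K_t\|_\infty\mathbf 1_\Omega(x)\le K_t(xp)\le C\|K_t\|_\infty\,e^{-c|x|_\Omega^2}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: tails.} Choose $L=L(d)\ge1$ so large that $\sup_{s\le t}\ell_{Lt}(z_s)<1/10$ with positive probability, and fix one such path $\zeta_s=(\gamma_s,s)$. Use the stopping times \eqref{eq:stop} for $\ell_{Lt}$ and $\eta=1/10$. If $\tau_m\le t$, at least half of the first $m$ gaps are at most $2t/m$. By Lemma \ref{le:exit}, for all $m\geq C$,
\[
\PP(\tau_m\le t)\le2^m\big(2e^{-cm}\big)^{m/2},
\]
and so $\PP(\tau_m\le t)\le Ce^{-cm^2}$ for all $m$.

The path $\omega_s=z_s\zeta_s^{-1}$ lies in $G$. For $\tau_j\le s\le\min(\tau_{j+1},t)$, the element
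\[
\omega_{\tau_j}^{-1}\omega_s=\zeta_{\tau_j}\,(z_{\tau_j}^{-1}z_s)\,\zeta_s^{-1}
\]
depends continuously on $s$ and satisfies $\ell_{Lt}<3/10$. It thus lies in $W_0=\Omega(Lt,3/10)$. With $\gamma=\gamma_{t/2}$ and $S_m=W_0^m\gamma$, we obtain
\[
\mu_{t/2}(G\setminus S_m)\le Ce^{-cm^2}.
\]

\emph{Step 2: a pointwise bound.} Let $W=\Omega(Lt,1/2)$. Conjugation by $\gamma$ is conjugation by $\zeta_{t/2}$, so $\gamma W_0\gamma^{-1}\subset W$. Hence $S_mS_m\subset W^{2m}\gamma^2$. Let $g\notin W^{2m}\gamma^2$. In the integral $K_t(g)=\int K_{t/2}(h)K_{t/2}(h^{-1}g)\,\rmd h$, either $h$ or $h^{-1}g$ lies outside $S_m$. Therefore
\[
K_t(g)\le2\|K_{t/2}\|_\infty\,\mu_{t/2}(G\setminus S_m)\le C\|K_t\|_\infty e^{-cm^2}.
\]
In particular $|p\gamma^{-2}|_W\le C$, and so $K_t(xp)\le C\|K_t\|_\infty e^{-c|x|_W^2}$.

\emph{Step 3: the lower bound.} For $x\in\Omega$ and $g\in G$, \eqref{eq:sandwich} gives
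\[
|K_t(x^{-1}g)-K_t(g)|\le\|\mL_xK_{t/2}-K_{t/2}\|_2\,\|K_{t/2}\|_2\le\eta_1\mE(t/4).
\]
For small $\eta_1$ this is at most $\|K_t\|_\infty/2$. The lower bound follows, and with it $|\Omega|\,\|K_t\|_\infty\le2$. Lemma \ref{le:vollow} gives the reverse inequality. If also $\eta_1\le1/m_0$, then $|\Omega^{m_0}|\le C|\Omega|$ by \eqref{eq:volup}, and Proposition \ref{pr:growth} bounds $|\Omega^m|$.

\emph{Step 4: comparison of $W$ and $\Omega$.} By \eqref{eq:sandwich} we have $\ell_{Lt}\le C\ell_{t/4}$ on $G$, where $C$ does not depend on $\eta_1$. We take $\eta_1$ so small that $\ell_{Lt}\le1/2$ on $\Omega$. Then $\ell_{Lt}\le1$ on $W\Omega$, so $|W\Omega|\le C|\Omega|$ by \eqref{eq:volup}. Lemma \ref{le:chain} gives $|x|_\Omega\le C|x|_W$, and the upper bound follows from Step 2.
\end{proof}

\subsection{Entropy and Fisher Information}
Let $\tilde X_i$ be the right-invariant vector field that equals $X_i$ at $e$. In the integrals below, the integrand is taken to be zero where $K_t=0$.

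\begin{lemma}\label{le:fisher}
We have $\displaystyle\int_G\sum_{i\ge1}\frac{|\tilde X_iK_t|^2}{K_t}\le\frac Ct$.
\end{lemma}
\begin{proof}
Let $\mH(t)=-\int K_t\log K_t$. Clearly $\mH(t)\ge-\log\|K_t\|_\infty$. By Lemma \ref{le:shape}, $\int e^{-|x|_\Omega}\rmd x\le C|\Omega|$ and $\int|x|_\Omega K_t(xp)\,\rmd x\le C$. Gibbs' inequality, with a reference density proportional to $e^{-|x|_\Omega}$, then gives $\mH(t)\le-\log\|K_t\|_\infty+C$. Consequently $\mH(t)-\mH(t/2)\le C$.

In terms of the Kullback--Leibler divergence we have
\[
\mH(T+s)-\mH(T)=\E\,\mathrm{KL}\big(\mL_{g_s}K_T\,\big\|\,K_{T+s}\big).
\]
This is non-increasing in $T$, because right convolution of both arguments with $\mu_r$ does not increase the divergence. For $s=t/(2N)$ with $N\in\mathbb N$, it follows that $\mH(t+s)-\mH(t)\le C/N$. The divergence dominates the squared Hellinger distance. Hence $u=\sqrt{K_t}$ satisfies
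\begin{equation}\label{eq:hell}
\E\big\|\mL_{g_s}u-\sqrt{K_{t+s}}\big\|_2^2\le Cs/t .
\end{equation}

Let $\{\varphi_j\}\subset C_c^\infty(G)$ be a finite orthonormal family, and put $f_j(x)=\langle\mL_xu,\varphi_j\rangle$. These functions are smooth. By \eqref{eq:hell} and Bessel's inequality, $\sum_j\operatorname{Var}f_j(g_s)\le Cs/t$. As $s\to0$, the variable $(f_j(g_s)-f_j(e))/\sqrt s$ converges in law to a Gaussian with variance
\[
2\sum_{i\ge1}(X_if_j)(e)^2=2\sum_{i\ge1}\langle\tilde X_iu,\varphi_j\rangle^2 ,
\]
where $\tilde X_iu$ is a distribution. The variance is lower semicontinuous under convergence in law, so $\sum_{i,j}\langle\tilde X_iu,\varphi_j\rangle^2\le C/t$. Since the family was arbitrary, $\sum_i\|\tilde X_iu\|_2^2\le C/t$. This is the claim.
\end{proof}

\subsection{Main Theorem}
We can now state the main result.

\begin{theorem}\label{th:main}
For every $d$ there are $c,C>0$ with the following property. Let $G$ be a connected Lie group of polynomial growth and dimension at most $d$. Let $Q$ be a generator \eqref{eq:Q} that satisfies \eqref{eq:H}, let $t>0$, and let $p_t$ be a maximum point of $K_t$.
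\begin{enumerate}
\item (Doubling) We have $\|K_{2t}\|_\infty\le\|K_t\|_\infty\le C\|K_{2t}\|_\infty$.
\item (Shape) There is a domain $\Omega_t\subset G$ such that
\begin{equation}\label{eq:mainshape}
\boxed{\tfrac12\|K_t\|_\infty\mathbf 1_{\Omega_t}(x)\le K_t(p_tx)\le C\|K_t\|_\infty\,e^{-c|x|_{\Omega_t}^2}\qquad\text{for all }x\in G.}
\end{equation}
It satisfies $c\le|\Omega_t|\,\|K_t\|_\infty\le2$ and $|\Omega_t^m|\le Cm^C|\Omega_t|$ for all $m\ge1$. It contains $\exp(\sum_{i\ge1}v_iX_i)$ whenever $\|v\|\le c\sqrt t$.
\item (Gradients) We have
\begin{equation}\label{eq:maingrad}
\int_G\sum_{i\ge1}\frac{|X_iK_t|^2}{K_t}\le\frac Ct,\qquad
\sum_{i\ge1}|X_iK_t|^2\le\frac Ct\,\|K_t\|_\infty K_t ,
\end{equation}
and every bounded measurable real function $U$ satisfies the reverse Poincar\'e inequality
\begin{equation}\label{eq:revP}
\boxed{\sum_{i\ge1}|X_ie^{tQ}U|^2\le\frac Ct\Big(e^{tQ}(U^2)-(e^{tQ}U)^2\Big).}
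\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
The first item follows from Theorem \ref{th:doubling} and \eqref{eq:L2Linf}.

Let $X=\sum v_iX_i$. By Lemma \ref{le:fisher}, $\|\tilde XK_{t/4}\|_2^2\le C\|v\|^2\|K_{t/4}\|_\infty/t$. By \eqref{eq:sandwich}, $\ell_{t/4}(\exp X)\le C\|v\|/\sqrt t$. So the domain of Lemma \ref{le:shape} contains $\exp X$ when $\|v\|\le c\sqrt t$. The second item and the first inequality in \eqref{eq:maingrad} are now the mirror images of Lemmas \ref{le:shape} and \ref{le:fisher}; recall Section \ref{se:stoch}.

Finally, $\int X_iK_t=0$, so for every constant $b$,
\[
X_i(U*K_t)(g)=\int\big(U(gh^{-1})-b\big)\,X_iK_t(h)\,\rmd h .
\]
The Cauchy--Schwarz inequality with $b=(U*K_t)(g)$ gives \eqref{eq:revP}. Applying \eqref{eq:revP} at time $t/2$ to $U=K_{t/2}$, and using the first item, gives the second inequality in \eqref{eq:maingrad}.
\end{proof}

\begin{remark}
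The theorem is sharp in the following respects.
\begin{itemize}
\item No Gaussian lower bound can hold on all of $G$, because the kernel of the direction process vanishes for $\|\by\|>t$.
\item Among unimodular groups, polynomial growth is necessary. Otherwise the heat kernel of a Laplacian decays faster than every power of $t$ \cite{VSC}, which contradicts the first item.
\item For the planar direction process and its lift to the universal cover, \eqref{eq:revP} replaces the rates $t^{-1/4}$ (for exponents $p\ge2$) and $t^{-1/2}\log t$ of \cite{ABBF} by $t^{-1/2}$. On the cover, functions of the angle alone show that this rate is optimal.
\end{itemize}
\end{remark}

\section{Explicit Estimates on \texorpdfstring{$\quot$}{R3xS2}}\label{se:explicit}
In this section $K_t(\by,\bn)$ is the kernel of \eqref{eq:legal} started at $(\mathbf 0,\be_z)$, and constants are absolute unless stated otherwise. We write $\by=\by_\perp+y_\parallel\be_z$, and we let $\beta$ be the angle between $\bn$ and $\be_z$. The relevant scales are
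\begin{equation}\label{eq:scales}
\begin{gathered}
t_*=\min(t,1/D_{44}),\qquad\theta^2=D_{44}t_*,\qquad\bar y_t=a\,\frac{1-e^{-2D_{44}t}}{2D_{44}},\\
\sigma_\perp^2=\big(D_{11}+\theta^2D_{33}+\theta^2a^2t_*\big)\,t,\qquad
\sigma_\parallel^2=\big(D_{33}+\theta^2D_{11}+\theta^4a^2t_*\big)\,t .
\end{gathered}
\end{equation}
Note that $\theta\le1$, $\theta\sigma_\parallel\le\sigma_\perp$ and $\theta\sigma_\perp\le\sigma_\parallel$. With $w=y_\parallel-\bar y_t$, we define the volume $v_t=\theta^2\sigma_\perp^2\sigma_\parallel$ and the modulus $\rho_t\geq0$ by
\begin{equation}\label{eq:rho}
\rho_t(\by,\bn)^2=\frac{\beta^2}{\theta^2}
+\frac{\|\by_\perp\|^2}{\sigma_\perp^2+\min(\sigma_\parallel^2,\ \theta\sigma_\parallel\|\by_\perp\|)}
+\frac{w^2}{\sigma_\parallel^2+\min(\sigma_\perp^2,\ \theta\sigma_\perp|w|)} .
\end{equation}

\subsection{Moments of the Process}
Let $(\bY_t,\bN_t)$ be the process with density $K_t$.

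\begin{lemma}\label{le:moments}
We have $\E\,\beta(\bN_t)^2\le C\theta^2$, $\E\|\bY_{t,\perp}\|^2\le C\sigma_\perp^2$ and $\E(Y_{t,\parallel}-\bar y_t)^2\le C\sigma_\parallel^2$. Moreover,
\[
\PP\big(\|\bY_{t,\perp}\|\ge c\,|a|\,\theta\sqrt{t\,t_*}\big)\ge c .
\]
\end{lemma}
\begin{proof}
The orientation satisfies $\rmd\bN=-2D_{44}\bN\,\rmd s+\rmd\bM$, where $\bM$ is a martingale with $\rmd\langle\bM\rangle=2D_{44}(I-\bN\bN^T)\,\rmd s$. Hence $\E(1-\bN_s\cdot\be_z)\le2\theta^2$ for $s\le t$. This gives the first bound, and also $\E\|\bN_{s,\perp}\|^2\le4\theta^2$.

Put $\chi(r)=(1-e^{-2D_{44}r})/(2D_{44})$. Then
\[
\bY_t=\bar y_t\be_z+a\mathbf Z+\mathbf Z',\qquad\mathbf Z=\int_0^t\chi(t-s)\,\rmd\bM_s .
\]
Here, given the path $\bN$, the vector $\mathbf Z'$ is a centered Gaussian with covariance $2\int_0^t\big(D_{33}\bN\bN^T+D_{11}(I-\bN\bN^T)\big)\rmd s$. Since $D_{44}\int_0^t\chi^2$ is comparable to $\theta^2tt_*$, the other two moment bounds follow.

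By rotational symmetry, $\E(\bN_s\cdot\be_x)^2\le1/2$. So $Z=\mathbf Z\cdot\be_x$ satisfies $\E Z^2\ge c\,\theta^2tt_*$. The Burkholder--Davis--Gundy inequality gives $\E Z^4\le C(\theta^2tt_*)^2$. The last claim follows from the Paley--Zygmund inequality and the conditional symmetry of $\mathbf Z'$.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{th:explicit}
There are absolute constants $c,C>0$ such that, for all generators \eqref{eq:legal}, all $t>0$ and all $(\by,\bn)$,
\[
\boxed{K_t(\by,\bn)\le\frac{C}{v_t}\,e^{-c\,\rho_t(\by,\bn)^2}.}
\]
Conversely, $K_t\ge c/v_t$ on a subset of $\{\rho_t\le C\}$ of measure at least $c\,v_t$.
\end{theorem}
\begin{proof}
\emph{Step 1: lifting to SE(3).} Let $\mA_1,\mA_2,\mA_3$ generate the translations along the coordinate axes, and $\mA_4,\mA_5,\mA_6$ the rotations about them. For the given $t$, let $\tilde K_t$ be the kernel on SE(3) of
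\[
D_{11}(\mA_1^2+\mA_2^2)+D_{33}\mA_3^2+D_{44}(\mA_4^2+\mA_5^2)-a\mA_3+t^{-1}\mA_6^2 .
\]
This generator satisfies \eqref{eq:H}, with or without its last term, and it is invariant under conjugation by $H$. The last term commutes with the others. Its effect at time $t$ is a convolution with a fixed positive density on the circle $H$. Hence $\tilde K_t(\by,\bR)$ is comparable to $K_t(\by,\bR\be_z)$. Let $\Omega$ and $p$ be the domain and the maximum point that Theorem \ref{th:main} provides for $\tilde K_t$.

We call $\beta(\bR\be_z)$ the \emph{tilt} of $\bR$. It is subadditive under products. Let $B$ be the domain that consists of all $(\by,\bR)$ with tilt less than $\theta$, $\|\by_\perp\|<\sigma_\perp$ and $|y_\parallel|<\sigma_\parallel$, together with their inverses. Its measure is comparable to $v_t$.

\emph{Step 2: $B\subset\Omega^C$.} By Theorem \ref{th:main}, a bounded power of $\Omega$ contains $H$, all rotations of tilt at most $\theta$, the lateral translations of length at most $\sqrt{D_{11}t}$, and the axial translations of length at most $\sqrt{D_{33}t}$.

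By \eqref{eq:mainshape} and the growth bound, $\PP(g_t\notin p\Omega^m)\to0$ uniformly as $m\to\infty$. Let $h\in H$ be the half turn. Then $hg_th^{-1}$ has the same law as $g_t$. Together with Lemma \ref{le:moments}, this gives an absolute $m$ and an element $g=(\by,\bR)$ such that
\[
g,\ hgh^{-1}\in p\Omega^m,\qquad\text{the tilt of $\bR$ is at most } m\theta,\qquad\|\by_\perp\|\ge c|a|\theta\sqrt{tt_*}.
\]
The element $g^{-1}hgh^{-1}\in\Omega^{2m}$ is the translation by $-2\by_\perp$, multiplied on each side by a rotation of tilt at most $m\theta$. So this translation lies in $\Omega^C$. Sums of two of its $H$-conjugates fill a disc. Hence $\Omega^C$ contains all lateral translations of length at most $|a|\theta\sqrt{tt_*}$.

Suppose that a bounded power of $\Omega$ contains all axial translations of length at most $L$. Conjugating by rotations of tilt $\theta$ and subtracting the axial part, we obtain all lateral translations of length at most $L\sin\theta$. The same holds with the two directions exchanged. This yields first the lateral length $\sigma_\perp$, and then the axial length $\sigma_\parallel$. Thus $B\subset\Omega^C$, and $v_t\le C|\Omega|$.

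\emph{Step 3: $\Omega\subset B^C$.} Let $\bar p=(\bar y_t\be_z,I)$. By Lemma \ref{le:moments} and Chebyshev's inequality, half of the mass of $\tilde K_t$ lies in a subset of $\bar pB^C$ of measure at most $Cv_t$. Hence $\|\tilde K_t\|_\infty\ge c/v_t$. So $|\Omega|$ and $1/\|\tilde K_t\|_\infty$ are both comparable to $v_t$. By Step 2, $|\Omega B|\le C|B|$, and Lemma \ref{le:chain} gives $\Omega\subset B^C$. A set $p\Omega^C$ carries more than half of the mass, so it meets $\bar pB^C$. Therefore $p\in\bar pB^C$.

\emph{Step 4: the modulus.} If $(\by,\bR)\in\bar pB^m$, then the tilt of $\bR$ is at most $m\theta$, and
\[
\|\by_\perp\|\le2m\big(\sigma_\perp+\min(m\theta,1)\sigma_\parallel\big),\qquad
|w|\le2m\big(\sigma_\parallel+\min(m\theta,1)\sigma_\perp\big).
\]
These inequalities imply $\rho_t\le Cm$. Thus $\rho_t(px)\le C(1+|x|_\Omega)$, and both claims follow from \eqref{eq:mainshape}.
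\end{proof}

For example, the heights of the diffusion kernel and of the direction process kernel are, up to absolute factors,
\[
\|K^1_t\|_\infty\asymp\frac{1}{(D_{33}t)^{3/2}\min(D_{44}t,1)^2},\qquad
\|K^2_t\|_\infty\asymp\max\Big(\frac{1}{D_{44}^3t^6},\ \Big(\frac{D_{44}}{t}\Big)^{3/2}\Big).
\]

\subsection{Time-Integrated Processes and Resolvent Kernels}
For $i=1,2$ and $\alpha>0$, the convolution of $k$ resolvent kernels of $Q_i$ is the kernel for a Gamma-distributed traveling time:
\[
R^i_k=\int_0^\infty K^i_t\,\frac{\alpha^kt^{k-1}}{(k-1)!}\,e^{-\alpha t}\,\rmd t .
\]

\begin{corollary}\label{co:gamma}
The kernel $R^1_k$ is bounded if and only if $k\ge4$. The kernel $R^2_k$ is bounded if and only if $k\ge5$.
\end{corollary}
\begin{proof}
Here constants may depend on the coefficients, on $\alpha$ and on $k$. The times $t\ge1$ contribute a bounded function. For $t\le1$, Theorem \ref{th:explicit} gives
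\[
K^1_t\le Ct^{-7/2},\qquad K^2_t\le Ct^{-6}\exp\big(-c|y_\parallel-\bar y_t|/t^2\big).
\]
The first bound settles $i=1$, $k\ge4$. For $i=2$, there is $t_0\in[0,1]$, depending on $\by$, with $|y_\parallel-\bar y_t|\ge c|t-t_0|$ on $[0,1]$. The integral $\int_0^1t^{-2}e^{-c|t-t_0|/t^2}\rmd t$ is bounded uniformly in $t_0$, as one sees by treating $t_0/2\le t\le2t_0$ separately. This settles $k\ge5$.

Conversely, let $s$ be small. By Lemma \ref{le:moments}, all $K^i_t$ with $s/2\le t\le s$ give mass at least $1/2$ to one box around $(\mathbf 0,\be_z)$. Its angular, lateral and axial sizes are of order $(s^{1/2},s,s^{1/2})$ for $i=1$, and $(s^{1/2},s^{3/2},s)$ for $i=2$. Its measure is thus $O(s^{7/2})$, respectively $O(s^5)$, while its mass under $R^i_k$ is at least $cs^k$. Let $s\to0$.
\end{proof}

This corrects the thresholds $k\ge2$ and $k\ge4$ stated in \cite[Section 3.2.2]{PD}, which were obtained by estimating the terms of the eigenfunction series one at a time.

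\section{Conclusion}\label{se:conclusion}
On a Lie group of polynomial growth, every left-invariant convection-diffusion kernel is, at every time, essentially constant on a translate of a connected set and decays like a Gaussian away from it. The volume of this set is doubling in time, and the gradient of the kernel obeys the Euclidean rate. By Theorem \ref{th:main}, these statements hold with constants that depend only on the dimension. On $\quot$, Theorem \ref{th:explicit} gives one closed-form estimate for diffusion, for the direction process and for their mixtures, at all times.

Two questions remain open. Our constants are not explicit, because Lemma \ref{le:frattini} uses compactness. Furthermore, for a general group the set $\Omega_t$ is defined through the kernel, and it would be useful to compute it from $\mathbf D$ and $\mathbf a$ as we did on $\quot$.

\appendix
\renewcommand{\thetheorem}{\Alph{section}.\arabic{theorem}}

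\section{Proof of Proposition \ref{pr:growth}}\label{app:growth}
We write $d$ in place of $d+1$, and we let $\varrho$ denote the spectral radius. We prove the following statement by induction on the dimension.
\begin{quote}
$(*)$ There is $m_0=m_0(d)$ such that, for every domain $A$ and every $m$, the set $A^m$ is covered by $C(d,m)$ left translates of $A^{m_0}$.
\end{quote}
Applying $(*)$ with $m=2m_0$ to the domains $A^{2^j}$ gives $|A^{2^{j+1}m_0}|\le C|A^{2^jm_0}|$, and the proposition follows.

The convex bodies below are modeled on the boxes of Nagel, Stein and Wainger \cite{NSW}. Lemma \ref{le:hull} is a variant of an inequality of Bochi \cite{Bo}. The use of Brouwer's theorem in Lemma \ref{le:fill} goes back to Goto \cite{Go}, and Lemma \ref{le:frattini} is a uniform version of the Frattini argument.

\subsection{Linear Algebra}
On each irreducible subquotient of $\fg$, the group $\Ad(G)$ has bounded traces. By Burnside's argument it is bounded there, and so it preserves an inner product. We fix a basis in which all $\Ad(g)$ are block triangular with orthogonal diagonal blocks. The diagonal blocks of $\ad x$ are then skew-symmetric, with Euclidean norm at most $\varrho(\ad x)$.

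Let $P$ be an operator on a normed space of dimension at most $d$. By John's theorem and Cramer's rule, $\|(\zeta-P)^{-1}\|$ is bounded in terms of $d$, $\|P\|$ and the distance from $\zeta$ to the spectrum. If $\varrho(\ad x)\le1$, then $\ad x$ is the principal logarithm of $\Ad(\exp x)$. Cauchy's formula thus shows, for any norm on $\fg$:
\begin{equation}\label{eq:log}
\text{if $\varrho(\ad x)\le1$, then $\|\ad x\|$ is bounded in terms of $d$ and $\|\Ad(\exp x)\|$.}
\end{equation}
A symmetric convex body $V\subset\fg$ defines a norm and an operator norm, both denoted by $\|\cdot\|_V$.

\begin{lemma}\label{le:hull}
There is $q=q(d)$ with the following property. Let $\mP$ be a bounded set of block triangular operators whose diagonal blocks have Euclidean norm at most $1/2$. Let $E\subset\fg$ be bounded, symmetric and spanning. Then the closed convex hull $V$ of $\bigcup_{0\le j<q}\mP^jE$ satisfies $\|P\|_V\le1$ for all $P\in\mP$.
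\end{lemma}
\begin{proof}
Products of $j$ elements of $\mP$ tend to zero uniformly as $j\to\infty$. So the closed convex hull $V'$ of $\bigcup_{j\ge0}\mP^jE$ is a convex body, and $\|P\|_{V'}\le1$ on $\mP$. Every non-empty product $P'$ of elements of $\mP$ has $\varrho(P')\le1/2$. Hence $\|v-P'v\|_{V'}\ge c\|v\|_{V'}$ for all $v$.

Suppose that $v\in V'$ and $\|P_q\cdots P_1v\|_{V'}>1/2$. Then the points $P_j\cdots P_1v\in V'$, $1\le j\le q$, are $c/2$-separated. This is impossible for $q=q(d)$ large. Thus $\mP^qV'\subset V'/2$, and $V'$ lies in the closed convex hull of $V\cup V'/2$. Comparing support functions gives $V'=V$.
\end{proof}

\subsection{Boxes}
We fix a small $\kappa=\kappa(d)\in(0,1)$. A \emph{box} is a symmetric convex body $V\subset\fg$ with $\|[x,y]\|_V\le\kappa\|x\|_V\|y\|_V$. For a box, and for $\sum\|x_i\|_V\le L$ with $\kappa L$ small, the Baker--Campbell--Hausdorff formula gives
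\begin{equation}\label{eq:BCH}
\exp x_1\cdots\exp x_k=\exp\Big(\sum x_i+O(\kappa L^2)\Big),
\end{equation}
with an error term that is continuous in the $x_i$. Let $U=\exp V$. Then $U^2\subset\exp(3V)$. Covering $3V$ by translates of $V/2$ and using \eqref{eq:BCH} again, we see that $U^2$ is covered by $C$ left translates of $U$. Hence $U^m$ is covered by $C^m$ of them.

\begin{lemma}\label{le:fill}
Let $A$ be a domain, and let the box $V$ be the closed convex hull of a symmetric set $S$. Suppose that for each $y\in S$ there is a path $\gamma:[0,1]\to2V$ with $\gamma(0)=0$, $\|\gamma(1)-y\|_V\le\kappa$ and $\exp\gamma(s)\in A^N$ for all $s$. Then $\exp V\subset A^{CN}$.
\end{lemma}
\begin{proof}
Choose a basis $\{y_i\}\subset S$ whose determinant is at least half of the supremum over such bases. By Cramer's rule, $V\subset\sum_i[-2,2]\,y_i$. Extend the corresponding paths to $\R$ by
\[
\Gamma_i(j+s)=\exp(j\gamma_i(1))\exp(\gamma_i(s)),\qquad j\in\mathbb Z,\ s\in[0,1].
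\]
Let $R=2(4d+1)$. On the cube $|r_i|\le R$, the product $\prod_i\Gamma_i(r_i)$ lies in $A^{CN}$. By \eqref{eq:BCH} it equals $\exp\Phi(r)$, where $\Phi$ is continuous and
\[
\Big\|\Phi(r)-\sum r_iy_i\Big\|_V\le3d+C\kappa\le4d .
\]
For $v\in V$, the map $\sum r_iy_i\mapsto v-\Phi(r)+\sum r_iy_i$ thus sends the cube into itself. At a fixed point, which exists by Brouwer's theorem, $\Phi(r)=v$.
\end{proof}

\begin{lemma}\label{le:slow}
There is $\eta_0=\eta_0(d)\in(0,1)$ with the following property. Let $A$ be a domain. Let $E\subset\fg$ be a bounded, open, connected and symmetric neighborhood of $0$ with $\exp E\subset A$ and $\varrho(\ad x)\le\eta_0$ on $E$. Then there is a box $V\supset E$ with $\exp V\subset A^C$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a large integer, to be chosen, and let $\eta_0=1/(2\lambda)$. Apply Lemma \ref{le:hull} to $\mP=\lambda\ad E$, and let $V$ be the resulting body. All norms below are those of $V$. For $x\in E$ we have $\|\ad x\|\le1/\lambda$. Since $\ad(\lambda[x,y])=\lambda[\ad x,\ad y]$, induction gives $\|\ad y\|\le2^j/\lambda$ on $\mP^jE$. So $\|[x,y]\|\le2^q\lambda^{-1}\|x\|\|y\|$ for all $x,y$, and $V$ is a box if $\lambda$ is large.

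For $j<q$ and $y\in\mP^jE$, we construct a path $\gamma$ from $0$ with
\[
\|\gamma(s)\|\le1+C/\lambda,\qquad\|\gamma(1)-y\|\le C/\lambda,\qquad\exp\gamma(s)\in A^{N_j},
\]
where $C$ does not depend on $\lambda$ and $N_j$ depends only on $j$ and $\lambda$. For $j=0$, take a path in $E$. Given such a path for $y$, and given $x\in E$, define by the Baker--Campbell--Hausdorff series
\[
\hat\gamma(s)=\lambda\log\big(e^xe^{\gamma(s)}e^{-x}e^{-\gamma(s)}\big)=\lambda[x,\gamma(s)]+O(1/\lambda).
\]
The error estimate holds because every further term of the series contains at least two brackets. Since $\|\lambda\ad x\|\le1$, the path $\hat\gamma$ has the required properties for $\lambda[x,y]$, with $N_{j+1}=\lambda(2N_j+2)$. Now fix $\lambda=\lambda(d)$ large and apply Lemma \ref{le:fill}.
\end{proof}

\begin{lemma}\label{le:dichotomy}
For every domain $A$ there is a box $V$ with $\exp V\subset A^C$ that has one of the following properties:
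\begin{enumerate}
\item[(a)] $A\subset\exp V$;
\item[(b)] $\|\Ad g\|_V\le2$ for all $g\in A$, and some $X\in V$ satisfies $\varrho(\ad X)\ge c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the component of $0$ in the open set $\{x:\exp x\in A^2,\ \varrho(\ad x)<\eta_0\}$. On $E$ the exponential map is a local diffeomorphism. The set $E$ is exhausted by bounded, open, connected and symmetric subsets, and Lemma \ref{le:slow} applies to each of them with the domain $A^2$.

Suppose first that $\varrho(\ad x)<\eta_0/2$ on $E$. Let $g(s)$ be a smooth path in $A^2$ that starts at $e$, and lift it to a path $x(s)$ in $E$ for as long as possible. By \eqref{eq:log}, $\ad x(s)$ stays bounded. Hence the inverse of the differential of $\exp$ stays bounded along the lift, and the lift has bounded speed. Its limit at the end of any interval of existence again lies in $E$, so it exists for all $s$. Thus $\exp E=A^2$. The closure of $A$ is a compact subset of $A^2$, so it lies in the image of one of the bounded subsets. Lemma \ref{le:slow} gives (a).

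Otherwise, Lemma \ref{le:slow} gives a box $V_1$ with $\exp V_1\subset A^C$ that contains some $X_1$ with $\varrho(\ad X_1)\ge\eta_0/2$. Apply Lemma \ref{le:hull} to $\mP=\frac12\Ad A$ and $V_1$. We obtain a body $V_2$ with $\|\Ad g\|_{V_2}\le2$ on $A$. It is the closed convex hull of the elements $y=2^{-j}\Ad(g)y_1$ with $j<q$, $g\in A^j$ and $y_1\in V_1$. Each such $y$ satisfies $\varrho(\ad y)\le1$, and $\exp(sy)\in A^C$ for $|s|\le1$. By \eqref{eq:log}, $\|\ad y\|_{V_2}\le C$. Hence $V=cV_2$ is a box for small $c$. Lemma \ref{le:fill}, applied with straight paths, gives $\exp V\subset A^C$. This proves (b) with $X=cX_1$.
\end{proof}

\subsection{Reduction to a Subgroup}
In case (b) the set $A$ may wind many times around a compact direction. We move this winding into a proper subgroup, while keeping the set connected.

\begin{lemma}\label{le:frattini}
For $\delta>0$ there is $R=R(d,\delta)$ with the following property. Let $A$ be a domain and $V$ a box, and put $U=\exp V$. Suppose that $\|\Ad g\|_V\le2$ on $A$, and that some $X\in V$ has $\varrho(\ad X)\ge\delta$. Then $G$ has a closed connected subgroup $G_0$ of smaller dimension such that
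\[
A\subset U^RA_0U^R ,
\]
where $A_0$ is the identity component of $G_0\cap U^RAU^R$.
\end{lemma}
\begin{proof}
Suppose that for each $n$ there are data $(G_n,A_n,V_n,X_n)$ for which $R=n$ fails. By John's theorem, after passing to a subsequence, we can identify all the Lie algebras with one Euclidean space on which their norms are uniformly equivalent to the Euclidean norm. We may assume that the brackets converge to the bracket of a Lie algebra $\bar\fg$, and that $X_n\to\bar X$. All operators in $\ad\bar\fg$ have imaginary spectrum, and $\varrho(\ad\bar X)\ge\delta$.

\emph{Step 1: a rigid subalgebra.} Write the $n$-th Lie algebra as $\fg_{0,n}\oplus\fg_{1,n}$. Here $\fg_{0,n}$ is the spectral subspace of $\ad X_n$ for the eigenvalues that tend to zero, and $\fg_{1,n}\neq0$ belongs to the others. These subspaces converge to the corresponding subspaces $\bar\fg_0$ and $\bar\fg_1$ of $\ad\bar X$. In this step we omit the index $n$; the argument applies uniformly for large $n$, and also to the limit.

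Eigenvalues add under brackets, so $[\fg_0,\fg_0]\subset\fg_0$ and $[\fg_0,\fg_1]\subset\fg_1$. Also $X\in\fg_0$ and $[X,\fg_1]=\fg_1$. Hence the identity component $G_0$ of the normalizer of $\fg_0$ is a closed subgroup of smaller dimension.

We claim that there is $\varepsilon>0$ such that every subalgebra $\fh$ within distance $\varepsilon$ of $\fg_0$ in the Grassmannian has the form
\begin{equation}\label{eq:rigid}
\fh=e^{\ad x}\fg_0,\qquad x=x(\fh)\in\fg_1\cap V,
\end{equation}
where $x$ is continuous and $x(\fg_0)=0$. (In the limit, a fixed ball takes the place of $V$.)

Indeed, the map $(x,z)\mapsto e^{\ad x}(X+z)$ on $\fg_1\times\fg_0$ has the invertible differential $(x,z)\mapsto[x,X]+z$ at the origin. By the inverse function theorem, the unique point of $\fh\cap(X+\fg_1)$ equals $e^{\ad x}(X+z)$, with $x$ and $z$ small and continuous in $\fh$. The subalgebra $e^{-\ad x}\fh$ contains $X+z$, so it is invariant under $\ad(X+z)$. This operator preserves $\fg_0$ and $\fg_1$ and has disjoint spectra on them. An invariant subspace is therefore the sum of its intersections with $\fg_0$ and $\fg_1$. Since $e^{-\ad x}\fh$ is close to $\fg_0$, it equals $\fg_0$.

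\emph{Step 2: the orbit has finite fundamental group.} Let $\mY$ be the orbit of $\bar\fg_0$ under the identity component $\Aut^0(\bar\fg)$. Let $I$ be the connected normal subgroup with Lie algebra $\ad[\bar\fg,\bar\fg]$. Since $\bar\fg_1\subset[\bar\fg,\bar\fg]$, \eqref{eq:rigid} shows that one orbit of $I$ in $\mY$ is open. By normality all its orbits are open, so $I$ acts transitively.

The derived algebra of a linear Lie algebra is algebraic, and its radical consists of nilpotent operators \cite{Ch}. A Levi factor of $\bar\fg$ is compact, because $\ad\bar\fg$ has imaginary spectrum. So $I$ is the identity component of a real algebraic group, and it is a semidirect product of a compact semisimple group and a unipotent group. By Weyl's theorem, $\pi_1(I)$ is finite. The stabilizer of $\bar\fg_0$ in $I$ is open and closed in a real algebraic set, so it has finitely many components. Hence $\pi_1(\mY)$ is finite.

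Let $\bar G$ be the simply connected group of $\bar\fg$, and let $\bar G_0$ be the identity component of the normalizer of $\bar\fg_0$. Then $\tilde\mY=\bar G/\bar G_0$ is a finite cover of $\mY$.

\emph{Step 3: a compact family of controls.} The operators $\Ad g$, $g\in A_n$, and their inverses are uniformly bounded. As $n\to\infty$, they therefore lie within $o(1)$ of a compact subset of the manifold $\Aut(\bar\fg)$. Let $g(s)$ be a path in $A_n$ that starts at $e$. Projecting $\Ad g(s)$ to this manifold and applying the result to $\bar\fg_0$, we obtain a path $y(s)$ in $\mY$ within $o(1)$ of $\Ad(g(s))\fg_{0,n}$. It lies in a compact subset of $\mY$ that depends neither on $n$ nor on the path. By Step 2, its lift $\tilde y(s)$ from the base point lies in a fixed compact set $Z\subset\tilde\mY$.

For a continuous control $u:[0,1]\to\bar\fg$, let $\bar k(u)\in\bar G$ and $k_n(u)\in G_n$ be the endpoints of the solutions of $k^{-1}\dot k=u$, $k(0)=e$. Since $\bar G$ is simply connected and $\bar G_0$ is connected, the controls for which $\bar k(u)\bar G_0$ lies in a given connected open subset of $\tilde\mY$ form a path-connected set.

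Let $\varepsilon'>0$. Cover $Z$ by finitely many connected open sets $W_i$ whose images in the Grassmannian have diameter less than $\varepsilon'$, with the base point in $W_1$. Choose controls $u_i$ with $\bar k(u_i)\bar G_0\in W_i$ and $u_1=0$. Whenever $W_i\cap W_j\neq\emptyset$, choose a path of controls from $u_i$ to $u_j$ along which $\bar k(u)\bar G_0\in W_i\cup W_j$.

These finitely many paths, together with the $u_i$, form a compact set of controls. On this set, $\Ad k_n(u)\to\Ad\bar k(u)$ uniformly. The brackets are uniformly bounded, so on short time intervals the increments of the solutions lie in $U_n$. Hence $k_n(u)\in U_n^R$, for some $R\geq1$ that does not depend on $n$.

\emph{Step 4: following the path.} Divide $[0,1]$ into intervals on each of which $\tilde y$ stays in one set $W_i$, beginning with $W_1$. On such an interval, keep the control equal to $u_i$. At each division point, keep $s$ fixed and move the control along the chosen path to the next $u_j$. This produces a continuous path $r\mapsto(s(r),u(r))$, starting at $(0,0)$, along which $\Ad(k_n(u))\fg_{0,n}$ stays within $\varepsilon'+o(1)$ of $\Ad(g(s))\fg_{0,n}$.

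The operators $\Ad g(s)^{\pm1}$ are uniformly bounded. So if $\varepsilon'$ was chosen small enough and $n$ is large, \eqref{eq:rigid} applies to $\fh=\Ad(g(s)^{-1}k_n(u))\fg_{0,n}$. Then
\[
h=\exp(-x(\fh))\,g(s)^{-1}k_n(u)
\]
is a continuous path that starts at $e$, normalizes $\fg_{0,n}$ and lies in $U_nA_nU_n^R$. It therefore lies in $A_0$. At its end we get $g(1)=k_n(u)\,h^{-1}\exp(-x)\in U_n^RA_0U_n$.

Every point of $A_n$ is the end of such a path $g$, and the required size of $n$ does not depend on the path. For large $n\ge R$ this contradicts the choice of the data.
\end{proof}

\subsection{The Induction}
\begin{proof}[Proof of $(*)$]
The statement is trivial in dimension zero. Let $V$ be the box of Lemma \ref{le:dichotomy}, and let $U=\exp V\subset A^C$. In case (a), the set $A^m\subset U^m$ is covered by $C^m$ left translates of $U$, and we are done.

In case (b), apply Lemma \ref{le:frattini}. The group $G_0$ has polynomial growth, since its adjoint eigenvalues are among those of $G$. The set $A_0\subset A^C$ is a domain in $G_0$. For $g\in A^j$ we have $gUg^{-1}\subset U^{2^j}$. So a power of $U$ can be moved past an element of $A_0$, at the price of a bounded factor in the exponent. This gives
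\[
A^m\subset A_0^m\,U^{C(m)} .
\]
By induction, $A_0^m\subset F_0A_0^{m_1}$, where $m_1=m_0(d-1)$ and $F_0$ has at most $C(m)$ elements. Furthermore,
\[
A_0^{m_1}U^{C(m)}\subset U^{C'(m)}A_0^{m_1}\subset F_1UA_0^{m_1},
\]
where $F_1$ has at most $C''(m)$ elements. Finally, $UA_0^{m_1}\subset A^{m_0}$ for some $m_0$ that depends only on $d$. Hence $A^m\subset F_0F_1A^{m_0}$.
\end{proof}

\end{document}
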